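\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mmod}[1]{\,\,({\rm mod}\,\,#1)}
\newcommand{\bgam}{{\boldsymbol\gamma}}
\newcommand{\blam}{{\boldsymbol\lambda}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\,\mathrm d}
\def\eps{\varepsilon}
\def\le{\leqslant} \def\ge{\geqslant}

\begin{document}
\title[A square and higher powers]{Sums of a square and higher powers:\\ large values on product sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that when $k$ is large, every large integer is the sum of a square and at most $1.745k$ positive $k$-th powers, and we obtain a lower bound of the expected order for the number of representations. The coefficient known previously, due to Br\"udern and Wooley, is $2.136294\ldots$. The progress comes from new admissible exponents for smooth Weyl sums of large degree. These are asymptotically best possible for moments of order up to $2k/3$.
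\end{abstract}

\maketitle

\section{Introduction}
In additive problems where most summands are $k$-th powers, the number of variables that the circle method requires is governed by the moments of smooth Weyl sums. Write $\mathscr A(P,R)$ for the set of natural numbers up to $P$ with no prime factor exceeding $R$. With $e(z)=\mathrm e^{2\pi \mathrm iz}$, put
\[
f(\alpha;P,R)=\sum_{x\in\mathscr A(P,R)}e(\alpha x^k),\qquad U_s(P,R)=\int_0^1|f(\alpha;P,R)|^s\dd\alpha .
\]
A number $\Delta_s$ is {\em admissible} for $s$ if for each $\eps>0$ there is an $\eta>0$ such that $U_s(P,R)\ll P^{s-k+\Delta_s+\eps}$ for $1\le R\le P^\eta$. The exponent $k$ is always admissible, and no exponent below $k-s/2$ is. Building on work of Vaughan \cite{V89}, Wooley \cite{W92,W93} showed by repeated efficient differencing that $\delta k$ is admissible for even $s$ whenever $0<\delta<1$ and
\begin{equation}\label{1.1}
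s\ge \bigl(1-\delta+\log(1/\delta)\bigr)k .
\end{equation}

Our subject is the equation
\begin{equation}\label{1.2}
x^2+y_1^k+\ldots+y_s^k=n .
\end{equation}
Let $r_{k,s}(n)$ count its solutions in non-negative integers, and let $s_0(k)$ be the least $s$ for which $r_{k,s}(n)\gg n^{s/k-1/2}$ for all large $n$. The study of \eqref{1.2} goes back to Stanley \cite{Stan}, who needed exponentially many $k$-th powers, and Vaughan \cite{V86} proved that $s_0(3)\le5$. Br\"udern and Wooley \cite[Theorem 1.1]{BW}, using their major arc moment estimates \cite{WP,BWmaj}, obtained the linear bound
\begin{equation}\label{1.3}
s_0(k)\le\lfloor c_0k\rfloor+2,\qquad c_0=\tfrac34+2\log2=2.136294\ldots ,
\end{equation}
for all $k\ge3$. Their argument calls for an admissible exponent smaller than $k/4$, and $c_0$ is the coefficient in \eqref{1.1} at $\delta=\frac14$.

Very recently Chow and Dietmann \cite{CD} proved that $G(k)\ll k$ in Waring's problem. Explicit forms of this bound are due to Davidson \cite{Dav}, Wooley \cite{W26}, and Davidson and Wooley \cite{DW}, the last of these giving $\limsup G(k)/k\le6.1918$. What matters for $G(k)$ is the removal of the logarithm from \eqref{1.1} when $\delta$ is small. For large $k$, the iteration in \cite{Dav} takes over from \eqref{1.1} only near $\delta=0.12$, and so far as we know \eqref{1.3} has not been improved.

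\begin{theorem}\label{thm1.1}
Put
\[
c=\tfrac23+\log\tfrac43+\tfrac13\log5+\tfrac83\log\tfrac{11}{10}=1.744988\ldots ,
\]
and let $c'>c$. If $k$ is sufficiently large in terms of $c'$, and $s\ge c'k$, then $r_{k,s}(n)\gg n^{s/k-1/2}$ for all large $n$. In particular, for all large $k$ one has
\[
s_0(k)\le1.745k .
\]
\end{theorem}

There is a similar gain when the square has prime argument. Let $\widetilde r_{k,s}(n)$ count the solutions of \eqref{1.2} in natural numbers with $x$ prime. In \cite[Theorem 1.4]{BW} the following conclusion is reached for $s\ge\widetilde ck+3$, where $\widetilde c=3.3532\ldots$.

\begin{theorem}\label{thm1.2}
If $k$ is sufficiently large and $s\ge2.57k$, then $\widetilde r_{k,s}(n)\gg n^{s/k-1/2}(\log n)^{-1}$ for all large $n$.
\end{theorem}

Both theorems rest on a mean value estimate. For $0<\kappa\le1$ define
\begin{equation}\label{1.4}
\rho(\kappa)=\begin{cases}2\kappa/(1+\kappa),&0<\kappa\le\frac12,\\ 2\kappa/(2-\kappa),&\frac12\le\kappa\le\frac23,\\ 1,&\frac23\le\kappa\le1,\end{cases}
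\qquad \sigma(\kappa)=\frac{\kappa+(1-\kappa)\rho(\kappa)}2 ,
\end{equation}
and put $\Theta(\delta)=\int_\delta^1\sigma(\kappa)^{-1}\dd\kappa$. Partial fractions give
\begin{equation}\label{1.5}
\Theta(\delta)=\begin{cases}2(1-\delta),&\frac23\le\delta\le1,\\[2pt]
\frac23+\log\frac2{3\delta}+\frac13\log\frac{4-3\delta}2,&\frac12\le\delta\le\frac23,\\[2pt]
\Theta(\frac12)+\frac23\log\frac1{2\delta}+\frac83\log\frac{6-2\delta}5,&0<\delta\le\frac12,\end{cases}
\end{equation}
so that $c=\Theta(\frac14)$.

\begin{theorem}\label{thm1.3}
Let $0<\delta<1$ and $\Theta'>\Theta(\delta)$. If $k$ is sufficiently large in terms of $\delta$ and $\Theta'$, then $\delta k$ is admissible for every $s\ge\Theta'k$.
\end{theorem}

The condition \eqref{1.1} corresponds to the smaller function $\kappa/(1+\kappa)$ in place of $\sigma(\kappa)$, so Theorem \ref{thm1.3} improves on it for every fixed $\delta$. For $s\le2k/3$ we obtain $\Delta_s=k-s/2+o(k)$, which is best possible apart from the term $o(k)$.

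The proof studies the points at which a Weyl sum is large on a fibre of the map $\alpha\mapsto m^k\alpha$. This point of view, and the separate treatment of sums dominated by the multiples of one number, are taken from Chow and Dietmann \cite{CD}. They, and Davidson, use pointwise bounds for exponential sums with denominators dividing $m^k$. We let $m$ have many coprime factors, and show that if there are too many large values, then they fill a substantial part of a {\em product set} in the coordinates given by the Chinese remainder theorem. An average over a product set factorises, and it still does so after Poisson summation. Hence we may split the modulus in two, apply Cauchy's inequality, pass to the dual sum, and repeat.

Several ingredients have precedents. The $p$-adic form of van der Corput's $B$-process is due to Mili\'cevi\'c \cite{Mil}, and was brought into Waring's problem in \cite{Dav}. Reflection on difference sets occurs in Heath-Brown's work \cite{HB} on Dirichlet polynomials. Lemma \ref{lem4.2} is a version of the principle that conditioning produces approximate independence (see \cite{RT}), and Lemma \ref{lem5.1} borrows the notion of a spread family from \cite{ALWZ}. We have not seen the preprint \cite{W26}. It is described in \cite{DW} as resting on a two-modulus estimate, which may well be akin to our splitting of the modulus, and we claim no priority for that step.

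Sections 2 and 3 develop the reflection process. In Section 4 we bound the number of large values on a fibre, and in Sections 5 and 6 we convert this bound into Theorem \ref{thm1.3}. The other two theorems are deduced in Section 7. The last section records what remains open.

Statements involving $\eps$ are asserted for every $\eps>0$. Implicit constants may depend on $k$, $s$, $\eps$ and the other fixed parameters, and the variables $P$, $X$ and $Y$ are large in terms of all of these. Throughout we write $k^\dagger=k(k-1)(k-2)$.

\section{Monomial phases}
In this section $p$ is a prime with $p\nmid k^\dagger$, so that $p$ is odd. Let $\psi_p$ be the character of $\mathbb Q_p/\Z_p$ with $\psi_p(a/p^t)=e(a/p^t)$ for $a\in\Z$. With the same definition at all primes, one has $e(\alpha)=\prod_p\psi_p(\alpha)$ for rational $\alpha$.

Let $\nu\in\{1,2\}$. A {\em unit class} is a set $\mathscr D=\mathbf a+p\Z_p^\nu$ in which all $a_i$ are units. The complete local ring $\mathcal O(\mathscr D)=\Z_p[[\mathbf x-\mathbf a]]$ does not depend on the choice of $\mathbf a\in\mathscr D$, and its elements converge on $\mathscr D$. A {\em series on} $\mathscr D$ is an element of $\mathcal O(\mathscr D)[1/p]$. For $\bgam\in\Z_p^\nu$, the binomial expansion defines
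\[
(\mathbf x/\mathbf a)^\bgam=\prod_i(x_i/a_i)^{\gamma_i}\in\mathcal O(\mathscr D).
\]
We say that a series $\phi$ has {\em type} $\bgam$ and {\em level} $t$ if $p^t\phi\in\mathcal O(\mathscr D)$ and
\[
p^t\phi\equiv \lambda(\mathbf x/\mathbf a)^\bgam\mmod p
\]
for some unit $\lambda$. The class of $\lambda$ modulo $p$ is the {\em leading coefficient}. The zero series has every type, and level $-\infty$.

If $\phi$ has level at most $1$, then $\psi_p(\phi)$ is constant on $\mathscr D$. Multiplying the variables by units preserves type and level. If $\nu=2$ and one variable is given a fixed value in its class, then the result has the same level, and its type is the remaining coordinate of $\bgam$.

Let $I$ be a non-empty subset of $\{1,\ldots,\nu\}$, and put $\Gamma=\sum_{i\in I}\gamma_i-1$. When $\Gamma$ and all $\gamma_i$ are units, define $\bgam^*$ by
\[
\gamma_i^*=\gamma_i/\Gamma\quad(i\in I),\qquad \gamma_i^*=-\gamma_i/\Gamma\quad(i\notin I).
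\]
We need only the following instances of the map $\bgam\mapsto\bgam^*$, in all of which the unit conditions follow from $p\nmid k^\dagger$:
\begin{align}
&k-1\longleftrightarrow\frac{k-1}{k-2},\qquad \frac{-1}{k-2}\longleftrightarrow\frac1{k-1}&&(\nu=1,\ I=\{1\}),\label{2.1}\\
&(k-1,1)\longmapsto\Bigl(\frac{k-1}{k-2},\frac{-1}{k-2}\Bigr)&&(\nu=2,\ I=\{1\}),\label{2.2}\\
&(k-1,1)\longleftrightarrow\Bigl(1,\frac1{k-1}\Bigr)&&(\nu=2,\ I=\{1,2\}).\label{2.3}
\end{align}

The first clause of the next lemma is the usual method of stationary phase. The second shows that it preserves the differences within a family of phases.

\begin{lemma}\label{lem2.1}
Let $\bgam$ and $I$ be as in \eqref{2.1}, \eqref{2.2} or \eqref{2.3}. Fix a unit class $\mathscr D=\mathbf a+p\Z_p^\nu$, an integer $t\ge2$ and a unit $\lambda$. Put $b_i=\lambda\gamma_i/a_i$ for $i\in I$ and $b_i=a_i$ for $i\notin I$, and let $\mathscr D^*=\mathbf b+p\Z_p^\nu$. To each series $\phi$ on $\mathscr D$ of type $\bgam$, level $t$ and leading coefficient $\lambda$ one may attach a series $\phi^*$ on $\mathscr D^*$, with the following properties.

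{\rm (a)} Let $\mathbf y\in\Z_p^\nu$ satisfy $y_i\equiv a_i\mmod p$ for $i\notin I$. Sum over $\mathbf x\in\mathscr D$, with $x_i$ running modulo $p^t$ for $i\in I$, and with $x_i=y_i$ for $i\notin I$. Then
\[
\sum_{\mathbf x}\psi_p\Bigl(\phi(\mathbf x)-p^{-t}\sum_{i\in I}x_iy_i\Bigr)=
\begin{cases}\zeta p^{t|I|/2}\psi_p(\phi^*(\mathbf y)),&\mathbf y\in\mathscr D^*,\\ 0,&\mathbf y\notin\mathscr D^*,\end{cases}
\]
where $|\zeta|=1$ and $\zeta$ is independent of $\mathbf y$ and $\phi$.

{\rm (b)} If $\phi_1-\phi_2$ has type $\bgam$, then $\phi_1^*-\phi_2^*$ has type $\bgam^*$ and the same level.
\end{lemma}

\begin{proof}
Write $\Phi=p^t\phi$. Modulo $p$ one has
\[
x_i\partial_i\Phi\equiv\lambda\gamma_i(\mathbf x/\mathbf a)^\bgam,\qquad
x_ix_j\partial_i\partial_j\Phi\equiv\lambda(\gamma_i\gamma_j-\delta_{ij}\gamma_i)(\mathbf x/\mathbf a)^\bgam .
\]
The matrix $(\gamma_i\gamma_j-\delta_{ij}\gamma_i)_{i,j\in I}$ has determinant $\pm\Gamma\prod_{i\in I}\gamma_i$, which is a unit. By Hensel's lemma over $\mathcal O(\mathscr D^*)$, the equations
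\[
\partial_i\Phi(\mathbf z)=y_i\quad(i\in I),\qquad z_i=y_i\quad(i\notin I)
\]
have a unique solution $\mathbf z\in\mathcal O(\mathscr D^*)^\nu$ congruent to $\mathbf a$ modulo the maximal ideal. Put $G(\mathbf x)=\Phi(\mathbf x)-\sum_{i\in I}x_iy_i$ and $\phi^*=p^{-t}G(\mathbf z)$.

Shifting the $x_i$ with $i\in I$ by multiples of $p^{\lceil t/2\rceil}$ restricts the sum in (a) to those $\mathbf x$ with $\partial_iG(\mathbf x)\equiv0\mmod{p^{\lfloor t/2\rfloor}}$ for all $i\in I$. There are none unless $\mathbf y\in\mathscr D^*$, and in that case they are given by $\mathbf x\equiv\mathbf z(\mathbf y)\mmod{p^{\lfloor t/2\rfloor}}$. If $t$ is even, all remaining terms equal $\psi_p(\phi^*(\mathbf y))$. If $t$ is odd, Taylor's expansion leaves in addition a non-degenerate quadratic Gauss sum modulo $p$. This depends only on the Hessian modulo $p$, and hence not on $\mathbf y$ or $\phi$. This proves (a).

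For (b) we may suppose that $\Phi_1-\Phi_2=p^v\Psi$, where $\Psi$ has type $\bgam$ and level $0$. Here $v\ge1$, since the leading coefficients agree. Uniqueness in Hensel's lemma modulo $p^v$ gives $\mathbf z_1\equiv\mathbf z_2\mmod{p^v}$. As $\mathbf z_2$ is a stationary point of $G_2$ in the variables indexed by $I$, it follows that
\[
G_1(\mathbf z_1)=G_2(\mathbf z_1)+p^v\Psi(\mathbf z_1)\equiv G_2(\mathbf z_2)+p^v\Psi(\mathbf z_1)\mmod{p^{2v}} .
\]
It remains to show that $Z=(\mathbf z_1/\mathbf a)^\bgam$ is congruent to $(\mathbf y/\mathbf b)^{\bgam^*}$ modulo $p$. For $i\in I$, the equations for $\mathbf z_1$ give $z_{1i}/a_i\equiv Zb_i/y_i$. Hence
\[
Z\equiv Z^{\Gamma+1}\prod_{i\in I}(y_i/b_i)^{-\gamma_i}\prod_{i\notin I}(y_i/b_i)^{\gamma_i}\mmod p .
\]
The power series over $\mathbb F_p$ with constant term $1$ form a $\Z_p$-module under exponentiation. Since $\Gamma$ is a unit, we may solve for $Z$, and (b) follows.
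\end{proof}

\section{The reflection process}
Fix $\kappa\in(0,\frac23]$ and $\theta\in(0,1)$, and suppose that $k\ge\max\{3,1/(\kappa\theta)\}$. We write $\rho=\rho(\kappa)$, $\sigma=\sigma(\kappa)$ and $Q=Y^\theta$.

A {\em block} of type $\bgam$ and modulus $m$ is a function $B$ on $\Z^\nu$ that vanishes outside a class $\mathbf a$ modulo $m$, with all $a_i$ coprime to $m$, and on this class has the form
\[
B(\mathbf x)=\sum_{w\in\mathscr W}\mu(w)\prod_{p\mid m}\psi_p(\phi_{w,p}(\mathbf x)).
\]
Here $\mathscr W$ is a finite set, $\phi_{w,p}$ is a series on $\mathbf a+p\Z_p^\nu$, and we require the following.
\begin{itemize}
\item[(B1)] The number $m$ is squarefree and coprime to $k^\dagger$, and $m^k\le Q$.
\item[(B2)] The complex weights satisfy $\sum_w|\mu(w)|\le1$ and $|\mu(w)|\le Q^{-\kappa}$.
\item[(B3)] When $w\ne w'$, each difference $\phi_{w,p}-\phi_{w',p}$ has type $\bgam$ and level at most $k$, and for at least one $p\mid m$ the level is positive.
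\end{itemize}
Note that $|B(\mathbf x)|\le1$. The modulus $m=1$ is allowed, and then $|\mathscr W|\le1$. A {\em system} is a collection of blocks of one type with pairwise coprime moduli.

When $\lambda_i\ge0$ and $\ell\ge0$, write $|\blam|=\sum_i\lambda_i$, and let $K(\bgam,\blam,\ell)$ be the least $K\ge1$ such that
\begin{equation}\label{3.1}
Y^{-|\blam|}\sum_{|x_i|\le Y^{\lambda_i}}|B_1(\mathbf x)\cdots B_j(\mathbf x)|\le K\bigl(Q^{-\kappa j/2}+Y^{-\ell}\bigr)
\end{equation}
for all $j\ge0$ and all systems $B_1,\ldots,B_j$ of type $\bgam$. Trivially,
\begin{equation}\label{3.2}
K(\bgam,\blam,\ell)\ll Y^\ell .
\end{equation}

\begin{lemma}\label{lem3.1}
Let $\bgam$ and $I$ be as in Lemma \ref{lem2.1}, and let $0\le\ell\le1$. For each $D$ with
\begin{equation}\label{3.3}
\max_{i\in I}\lambda_i\le D\le\ell/\kappa ,
\end{equation}
put $E=\sum_{i\in I}(\frac12D-\lambda_i)$, and let $\lambda_i^*=D-\lambda_i$ for $i\in I$ and $\lambda_i^*=\lambda_i$ for $i\notin I$. Suppose that for each such $D$ a number $\ell^*\ge0$ is given, and that
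\begin{equation}\label{3.4}
E\le-\tfrac12\ell\qquad\text{and}\qquad \ell^*\ge\ell+E .
\end{equation}
Then, uniformly in $\blam$ and $\ell$, and with an empty supremum read as $1$, one has
\[
K(\bgam,\blam,\ell)\ll Y^{3\theta}\sup_DK(\bgam^*,\blam^*,\ell^*).
\]
\end{lemma}

\begin{proof}
Denote the supremum by $K^*$. Given a system of $j$ blocks, put
\[
J=\min\{\lfloor j/2\rfloor,\lfloor\ell/(\kappa\theta)\rfloor\},\qquad L=Q^{\kappa J}.
\]
Then $L\le Y^\ell$ and $L^{-1}\le Y^\theta(Q^{-\kappa j/2}+Y^{-\ell})$. Moreover
\[
|B_1\cdots B_j|\le|B_1\cdots B_J|^2+|B_{J+1}\cdots B_{2J}|^2 .
\]
Let $\chi\ge0$ be a Schwartz function with $\chi\ge1$ on $[-1,1]$ and with Fourier transform supported in $[-1,1]$. Let $\Omega(\mathbf x)$ be the product of the factors $\chi(x_iY^{-\lambda_i})$ for $i\in I$, and of the indicator function of $|x_i|\le Y^{\lambda_i}$ for $i\notin I$. By symmetry, it suffices to show that
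\begin{equation}\label{3.5}
\sum_{\mathbf x}\Omega(\mathbf x)|B_1(\mathbf x)\cdots B_J(\mathbf x)|^2\ll Y^{|\blam|+2\theta}K^*L^{-1}.
\end{equation}
Let $m=m_1\cdots m_J$ be the product of the moduli. Then $m^k\le Q^J\le Y^{\ell/\kappa}$, whence $m\le Y^\theta$. The sum in \eqref{3.5} runs over a class $\mathbf a$ modulo $m$.

Expand each $|B_l|^2$ as a sum over $w_l,w_l'\in\mathscr W_l$. By (B2) we may fix all $w_l'$. For each $p\mid m_l$, we classify $w_l$ according to the series $\phi_{w_l,p}-\phi_{w_l',p}$. If its level $t_p$ is positive, we record $t_p$ and the leading coefficient. Otherwise we record only this fact, and put $t_p=0$. There are at most $\prod_{p\mid m}kp\ll m^2\le Y^{2\theta}$ classes in all, and each is a product set $\mathscr W_1'\times\cdots\times\mathscr W_J'$. It is therefore enough to show that $\Sigma\ll Y^{|\blam|}K^*L^{-1}$, where
\[
\Sigma=\sum_{\mathbf x\equiv\mathbf a\mmod m}\Omega(\mathbf x)\prod_{l=1}^J\ \sum_{w\in\mathscr W_l'}\mu_l(w)\prod_{p\mid m_l}\psi_p\bigl(\phi_{w,p}(\mathbf x)-\phi_{w_l',p}(\mathbf x)\bigr).
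\]

Let $m_l^*$ be the product of the primes $p\mid m_l$ with $t_p\ge2$. At a prime with $t_p\le1$, the phases of two members of $\mathscr W_l'$ differ by a series of level at most $0$. Hence, by (B3), the phases of distinct members differ by a series of positive level at some $p\mid m_l^*$. In particular, if all $m_l^*$ equal $1$, then each $\mathscr W_l'$ has at most one element, and (B2) gives $\Sigma\ll Y^{|\blam|}L^{-1}$.

Suppose now that some $m_l^*$ exceeds $1$. Put $q=\prod_{p\mid m}p^{\max(t_p,1)}$ and define $D$ by $q=Y^D$. Since $q\le m^k$, we have $D\le\ell/\kappa$. Apply Poisson summation modulo $q$ in the variables $x_i$ with $i\in I$. Writing $y_i$ for the dual variables, and $y_i=x_i$ for $i\notin I$, we find that
\[
\Sigma\ll\Bigl(\prod_{i\in I}Y^{\lambda_i}q^{-1}\Bigr)\sum_{|y_i|\le Y^{\lambda_i^*}}|C(\mathbf y)| ,
\]
where $C(\mathbf y)$ is the complete sum modulo $q$, twisted by $e(-\sum_{i\in I}x_iy_i/q)$. For each choice of the $w_l$, this complete sum is a product of local sums. At a prime with $t_p\le1$ the local sum has at most one term. That term is the product of a unimodular factor independent of the $w_l$, and a unimodular factor independent of $\mathbf y$ which we absorb into the weight $\mu_l$. At a prime with $t_p\ge2$ we apply Lemma \ref{lem2.1}(a), with $y_i$ multiplied by the unit $p^{t_p}/q$ for $i\in I$. Summation over the $w_l$ now yields
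\[
|C(\mathbf y)|\le q^{|I|/2}|B_1^*(\mathbf y)\cdots B_J^*(\mathbf y)| .
\]
By Lemma \ref{lem2.1}(b) and the preceding paragraph, $B_l^*$ is a block of type $\bgam^*$ and modulus $m_l^*$.

A block with modulus exceeding $1$ vanishes when a coordinate of $\mathbf y$ is zero. Thus $\Sigma=0$ unless $D\ge\lambda_i$ for all $i\in I$. In the latter case \eqref{3.3} holds, and \eqref{3.1} gives
\[
Y^{-|\blam|}\Sigma\ll Y^EK^*\bigl(L^{-1/2}+Y^{-\ell^*}\bigr).
\]
By \eqref{3.4}, we have $Y^E\le L^{-1/2}$ and $Y^{E-\ell^*}\le L^{-1}$. This proves \eqref{3.5}.
\end{proof}

We iterate this inequality, first in one variable. Put
\[
\tau=\min\Bigl\{\frac12,\frac{2\kappa}{1+\kappa}\Bigr\},\qquad \beta=\max\Bigl\{\frac12,\frac{1-\kappa}{1+\kappa}\Bigr\}<1 .
\]

\begin{lemma}\label{lem3.2}
Let $\gamma$ be one of the four exponents in \eqref{2.1}, and let $N\in\mathbb N$. Then, uniformly for $0\le\lambda\le1$, one has $K(\gamma,\lambda,\tau\lambda)\ll Y^{3N\theta+\beta^N}$.
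\end{lemma}

\begin{proof}
Take $\ell=\tau\lambda$ and $\ell^*=\tau\lambda^*$ in Lemma \ref{lem3.1}. In the range \eqref{3.3} one has $D\le2\lambda/(1+\kappa)$. Hence $\lambda^*=D-\lambda\le\beta\lambda$ and $E\le-\kappa\lambda/(1+\kappa)\le-\ell/2$. Also
\begin{equation}\label{3.6}
\ell+E-\ell^*=(D-2\lambda)(\tfrac12-\tau)\le0 .
\end{equation}
Thus \eqref{3.4} holds. We apply Lemma \ref{lem3.1} $N$ times, and finish with \eqref{3.2}.
\end{proof}

\begin{lemma}\label{lem3.3}
Let $\xi>0$, and let $\theta$ be sufficiently small in terms of $\kappa$ and $\xi$. Then every system of type $(k-1,1)$ with $j\ge2/(\kappa\theta)$ blocks satisfies
\[
\sum_{|x|\le Y}\ \sum_{|h|\le Y^\rho}|B_1(x,h)\cdots B_j(x,h)|\ll Y^{1+\xi}.
\]
\end{lemma}

\begin{proof}
We show that for each $N$ one has
\begin{equation}\label{3.7}
K\bigl((k-1,1),(1,\rho),\rho\bigr)\ll Y^{3(N+1)\theta+\beta^N}.
\end{equation}
Since $Q^{-\kappa j/2}\le Y^{-1}\le Y^{-\rho}$, the lemma then follows on choosing first $N$ and then $\theta$.

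Suppose that $\kappa\le\frac12$, so that $\rho=2\kappa/(1+\kappa)$. We apply Lemma \ref{lem3.1} once, with \eqref{2.2} and $\ell=\rho$. Here $1\le D\le2/(1+\kappa)$, so $E=\frac12D-1\le-\frac12\rho$, and $\blam^*=(D-1,\rho)$. Take $\ell^*=\tau\max\{D-1,\rho\}$. If $\tau=\frac12$, then $\ell^*\ge\frac12\rho\ge\ell+E$. Otherwise $\tau=\rho$, and $\ell^*\ge\ell+E$ follows from \eqref{3.6} with $\lambda=1$. To estimate $K(\bgam^*,\blam^*,\ell^*)$, fix the shorter variable and apply Lemma \ref{lem3.2} to the longer one. This gives \eqref{3.7}.

Now suppose that $\frac12\le\kappa\le\frac23$, so that $\rho\le1$ and $1/\kappa=1/\rho+1/2$. Consider either of the types in \eqref{2.3}, and a pair $\blam$ whose coordinates, in some order, are numbers $a,b$ with
\begin{equation}\label{3.8}
0\le b\le\min\{1,\rho a\}.
\end{equation}
Take $I=\{1,2\}$ and $\ell=b$. In the range \eqref{3.3} one has $a\le D\le b/\kappa\le a+\frac12b$, whence $E=D-a-b\le-\frac12b$. The coordinates of $\blam^*$ are $a^*=D-b$ and $b^*=D-a$, and we take $\ell^*=b^*=\ell+E$. Then $0\le b^*\le\frac12b$. Furthermore
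\[
(1-\rho)b^*\le(1-\rho)b\le\rho(a-b)=\rho(a^*-b^*),
\]
so that $a^*,b^*$ again satisfy \eqref{3.8}. We start with $(a,b)=(1,\rho)$, apply Lemma \ref{lem3.1} $N$ times, and obtain \eqref{3.7} from \eqref{3.2}.
\end{proof}

\section{Large values on a fibre}
Fix $\kappa\in(0,\frac23]$ and $\xi\in(0,\frac19]$. Choose $\theta\le\xi/5$ in accordance with Lemma \ref{lem3.3}, and put
\[
r_0=\bigl\lceil(3+\xi^{-1}+2\kappa^{-1})/\theta\bigr\rceil,\qquad r=\lceil r_0^2/\xi\rceil+1 .
\]
These numbers do not depend on $k$, and from now on $k$ is large in terms of $\kappa$ and $\xi$. We retain $Q=Y^\theta$ and write $M=Q^{1/k}$. We call $m_1,m_2,\ldots$ {\em standard moduli} if they are squarefree, pairwise coprime, coprime to $k^\dagger$, and lie in $[M^{1/2},M]$. We then put $q_i=m_i^k$, and $m_S=\prod_{i\in S}m_i$ for a set $S$ of indices.

Our first estimate is a mean square bound with respect to a product measure.

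\begin{lemma}\label{lem4.1}
Let $m_1,\ldots,m_{r_0}$ be standard moduli with product $m$. Let $\mu_i$ be functions on $\Z/q_i\Z$ with $0\le\mu_i(w)\le Q^{-\kappa-\xi}$ and $\sum_w\mu_i(w)\le1$. Then, whenever $|c_x|\le1$, one has
\[
\sum_{\mathbf w}\mu_1(w_1)\cdots\mu_{r_0}(w_{r_0})\biggl|\sum_{\substack{1\le x\le Y\\(x,m)=1}}c_xe\Bigl(x^k\sum_{i=1}^{r_0}\frac{w_i}{q_i}\Bigr)\biggr|^2\ll Y^{2-2\sigma+2\xi}.
\]
\end{lemma}

\begin{proof}
Since $k\ge r_0$, we have $m\le Y^\theta$. At the cost of a factor $m^2$ we restrict $x$ to one reduced class modulo $m$. Let $j\ge0$ be least with $q=q_1\cdots q_j\ge Y^{1-\rho}$. Then $j\le3/\theta$ and $q\le Y^{1-\rho+\theta}$. For $i\le j$ we use the bound $\mu_i\le q_i^{-\kappa}$, and then sum over $w_i$ by orthogonality. When $x\equiv y\mmod m$ and $(x,m)=1$, the congruence $x^k\equiv y^k\mmod q$ implies that $x\equiv y\mmod q$, because $(k,m)=1$. Hence the restricted mean square is at most
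\begin{equation}\label{4.1}
q^{1-\kappa}\sum_{x\equiv y\mmod q}\ \prod_{i>j}|\widehat\mu_i(y^k-x^k)|,\qquad \widehat\mu_i(z)=\sum_w\mu_i(w)e(wz/q_i),
\end{equation}
where $x,y\in[1,Y]$ lie in the chosen class modulo $m$.

The terms with $x=y$ contribute at most $Y$ to the sum. Put $m'=m_{j+1}\cdots m_{r_0}$. In the other terms write $y-x=qbh$, where $b$ is the largest divisor of $y-x$ composed of primes dividing $m'$. Then $m'\mid b$, $b\le Y$, $(h,m')=1$ and $|h|\le Y^\rho$. By Rankin's trick there are $O(Y^\theta)$ possible values of $b$. We fix $b$ and the class of $h$ modulo $m'$, at the total cost of a factor $O(Y^{2\theta})$.

Let $b_i=(b,q_i)$. At most $1/(\xi\theta)$ indices have $b_i>Q^\xi$, and we estimate the corresponding factors in \eqref{4.1} by $1$. At least $2/(\kappa\theta)$ indices $i>j$ remain. For each of these, we claim that $\widehat\mu_i((x+qbh)^k-x^k)$, restricted to the given class of $(x,h)$ modulo $m_i$, is a block of type $(k-1,1)$.

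Indeed, the phase depends only on $w$ modulo $q_i/b_i$. On collecting terms we obtain a sum over $1\le w\le q_i/b_i$ with weights at most $b_iQ^{-\kappa-\xi}\le Q^{-\kappa}$. For $p\mid m_i$ one has $p\mid b$, and so
\[
\phi_{w,p}=\frac w{q_i}\bigl((x+qbh)^k-x^k\bigr)=\frac{wqb}{q_i}\bigl(kx^{k-1}h+p\Psi(x,h)\bigr)
\]
with $\Psi\in\Z[x,h]$. Thus $\phi_{w,p}-\phi_{w',p}$ has type $(k-1,1)$ and level $k-\mathrm{ord}_p((w-w')b)$. If $w\ne w'$, then $q_i\nmid(w-w')b$, and this level is positive for some $p\mid m_i$. This proves the claim.

By Lemma \ref{lem3.3}, the original mean square is
\[
\ll Y^{4\theta}q^{1-\kappa}Y^{1+\xi}\ll Y^{1+(1-\kappa)(1-\rho)+\xi+5\theta}.
\]
Since $(1-\kappa)(1-\rho)=1-2\sigma$ by \eqref{1.4}, the proof is complete.
\end{proof}

A set of large values need not be a product set. It resembles one, however, after some coordinates are fixed and others are forgotten.

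\begin{lemma}\label{lem4.2}
Let $G_1,\ldots,G_r$ be sets with at most $Q$ elements, and let $\mathscr W\subseteq G_1\times\cdots\times G_r$ satisfy $|\mathscr W|\ge Q^{(\kappa+2\xi)r}$. Then there are disjoint sets $T_0,T_1\subseteq\{1,\ldots,r\}$ with $|T_1|=r_0$, a point $\mathbf z\in\prod_{i\in T_0}G_i$, and functions $\mu_i$ on $G_i$ $(i\in T_1)$ with $0\le\mu_i\le Q^{-\kappa-\xi}$ and $\sum_v\mu_i(v)\le1$, such that
\[
\sum_{\mathbf v\in\mathscr V}\ \prod_{i\in T_1}\mu_i(v_i)\gg Q^{-1}.
\]
Here $\mathscr V$ is the set of $\mathbf v\in\prod_{i\in T_1}G_i$ for which $(\mathbf z,\mathbf v)$ extends to an element of $\mathscr W$.
\end{lemma}

\begin{proof}
Give $\mathscr W$ the uniform probability measure. For $\mathbf w\in\mathscr W$ and $i\notin T$, let $\pi_i(T)=\pi_i(T;\mathbf w)$ be the probability that a random element agrees with $\mathbf w$ at $i$, given that it agrees with $\mathbf w$ on $T$. Let $T\subseteq T'$ and $i\notin T'$. Conditioning on the coordinates in $T'$ shows that the mean of $\pi_i(T)/\pi_i(T')$ over $\mathbf w$ is at most $1$. Likewise the mean of $1/\pi_i(T)$ is at most $Q$. By Markov's inequality there is a number $A=A(r)\ge1$ such that at least half of all $\mathbf w\in\mathscr W$ satisfy
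\begin{equation}\label{4.2}
\pi_i(T)\le A\pi_i(T')\qquad\text{and}\qquad\pi_i(T)\ge(AQ)^{-1}
\end{equation}
for all such $i$, $T$ and $T'$.

Fix one of these $\mathbf w$, and order the indices greedily. Having chosen $i_1,\ldots,i_{j-1}$, let $i_j$ minimise $\pi_i(\{i_1,\ldots,i_{j-1}\})$ among the remaining $i$, and denote the minimum by $\varpi_j$. Then $\varpi_1\cdots\varpi_r=|\mathscr W|^{-1}$. By \eqref{4.2} we have $(AQ)^{-1}\le\varpi_j\le1$, and $\varpi_j\le A\varpi_l$ whenever $j\le l$.

The product of the $r_0$ ratios $\varpi_{j+r_0}/\varpi_j$ with $j=1,1+r_0,\ldots,1+(r_0-1)r_0$ is at most $AQ$. For one of these $j$, the ratio is therefore at most $(AQ)^{1/r_0}$, and consequently
\[
\varpi_j\varpi_{j+1}\cdots\varpi_{j+r_0-1}\le(A\varpi_{j+r_0})^{r_0}\ll Q\varpi_j^{r_0}.
\]
Moreover $\varpi_j\le Q^{-\kappa-\xi}$. For otherwise $|\mathscr W|\ll Q^{r_0^2+(\kappa+\xi)r}$, which contradicts our hypothesis because $r_0^2<\xi r$. Put $T_0=\{i_1,\ldots,i_{j-1}\}$ and $T_1=\{i_j,\ldots,i_{j+r_0-1}\}$. The left hand side of the last display is the probability $\pi(T_1\mid T_0)$ of agreeing with $\mathbf w$ on $T_1$, given agreement on $T_0$. The minimality of $\varpi_j$ now yields
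\begin{equation}\label{4.3}
\pi(T_1\mid T_0)\ll Q\prod_{i\in T_1}\min\{\pi_i(T_0),Q^{-\kappa-\xi}\}.
\end{equation}

There are at most $3^r$ pairs $(T_0,T_1)$. Hence, for one pair and one point $\mathbf z$, the bound \eqref{4.3} holds for a proportion $\gg1$ of those $\mathbf w\in\mathscr W$ that equal $\mathbf z$ on $T_0$. Let $\mu_i(v)$ be the minimum of $Q^{-\kappa-\xi}$ and the probability that $w_i=v$, given that $\mathbf w=\mathbf z$ on $T_0$. The lemma follows on summing \eqref{4.3} over the distinct restrictions of these $\mathbf w$ to $T_1$.
\end{proof}

A coordinate $w_i/q_i$ can be forgotten by multiplying by a multiple of $q_i$. This motivates the following definitions. Given a set of integers $\mathscr Y\subseteq[1,Y]$, put
\begin{equation}\label{4.4}
g(\alpha)=\sum_{y\in\mathscr Y}e(\alpha y^k),\qquad \mathscr E=\{\alpha\in\mathbb R:|g(\alpha)|>Y^{1-\sigma+2\xi}\}.
\end{equation}
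Let $m_1,\ldots,m_r$ be standard moduli with product $m$. Denote by $\mathscr B(\mathbf m)$ the set of real $\alpha$ with the property that for every $S\subseteq\{1,\ldots,r\}$ there is a natural number $u\le Y^\xi$ with $(u,m)=m_S$ and $\alpha u^k\in\mathscr E$.

\begin{lemma}\label{lem4.3}
Suppose that $m$ is coprime to all elements of $\mathscr Y$. Then, for each real $\alpha$, at most $Q^{(\kappa+2\xi)r}$ of the points $\alpha+w/m^k$ $(1\le w\le m^k)$ lie in $\mathscr B(\mathbf m)$.
\end{lemma}

\begin{proof}
Modulo $1$, these are the points $\alpha+\sum_iw_i/q_i$ with $w_i\in\Z/q_i\Z$. Suppose that the assertion fails, and apply Lemma \ref{lem4.2} to the set of $\mathbf w$ for which the point lies in $\mathscr B(\mathbf m)$. Let $S$ be the complement of $T_0\cup T_1$, and put $\alpha'=\alpha+\sum_{i\in T_0}z_i/q_i$. If $(u,m)=m_S$, then $q_i\mid u^k$ for $i\in S$. Hence for each $\mathbf v\in\mathscr V$ there is a number $u\le Y^\xi$, coprime to $m_{T_1}$, with
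\[
u^k\Bigl(\alpha'+\sum_{i\in T_1}v_i/q_i\Bigr)\in\mathscr E .
\]
For fixed $u$, multiplication by $u^k$ permutes $\Z/q_i\Z$ for $i\in T_1$. We may therefore apply Lemma \ref{lem4.1}, with $c_y=e(\alpha'u^ky^k)$ for $y\in\mathscr Y$ and $c_y=0$ otherwise. By \eqref{4.4}, the points $\mathbf v$ associated with $u$ have product measure $O(Y^{-2\xi})$. Thus $\mathscr V$ has product measure $O(Y^{-\xi})$. Since $Q\le Y^{\xi/5}$, this contradicts Lemma \ref{lem4.2}.
\end{proof}

\section{Dilates of the large values}
We now show that the sets $\mathscr B(\mathbf m)$ capture all points at which a sum over dilates is not dominated by the multiples of a single number. Suppose that $2\le R\le M^\xi$. When $\omega$ is a probability measure on the natural numbers, write $\omega[d]$ for the measure of the set of multiples of $d$.

\begin{lemma}\label{lem5.1}
There is a number $C$, depending only on $r$, with the following property. Let $\omega$ be a probability measure on the squarefree numbers $u\in\mathscr A(Y,R)$ with $u\ge M^C$, and suppose that $\omega[d]\le d^{-1/4}$ for all $d\ge M$. Then there are pairwise coprime numbers $m_1,\ldots,m_r\in(M/R,M]$, with product $m$, such that
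\[
\omega[m]\ge m^{-1}(\log M)^{-2},
\]
and such that for each $S\subseteq\{1,\ldots,r\}$ some $u$ in the support of $\omega$ has $(u,m)=m_S$.
\end{lemma}

\begin{proof}
Put $H=M^{3r}$. Call $d\le H$ {\em light} if $\omega[d]<d^{-1}(\log M)^{-2}$. The multiples of light numbers have total measure at most $(1+\log H)(\log M)^{-2}<1$, so some $u_0$ in the support has no light divisor. By the divisor bound, the numbers $u$ with $(u,u_0)>H^5$ have measure $O(Y^\eps H^{-5/4})$, and this is smaller than $H^{-1}(\log M)^{-2}$. Hence, for each divisor $d\le H$ of $u_0$, there is an element $u(d)$ of the support with
\[
d\mid u(d)\qquad\text{and}\qquad(u(d),u_0)\le H^5 .
\]

Let $J=16r^24^r$ and $C=3J$. Since $u_0\ge M^{3J}$ is squarefree and $R$-smooth, it has pairwise coprime divisors $v_1,\ldots,v_J\in(M^2,M^3]$. When $S\subseteq\{1,\ldots,J\}$ and $|S|\le r$, put $u_S=u(\prod_{i\in S}v_i)$. Call $i\notin S$ {\em bad for} $S$ if $(v_i,u_S)>M^{2^{-r}}$. At most $15r2^r$ indices are bad for any given $S$. If an ordered $r$-tuple of distinct indices is chosen at random, then the probability that one of them is bad for some set of the others is at most
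\[
r2^r\cdot\frac{15r2^r}{J-r}<1 .
\]
After relabelling, we may thus suppose that no $i\le r$ is bad for a subset of $\{1,\ldots,r\}$.

For $i\le r$, delete from $v_i$ every prime that divides some $u_S$ with $S\subseteq\{1,\ldots,r\}\setminus\{i\}$. The number that remains exceeds $M$, and so has a divisor $m_i\in(M/R,M]$. Then $(u_S,m)=m_S$ for every $S\subseteq\{1,\ldots,r\}$. Finally, $m\le H$ and $m\mid u_0$, so $m$ is not light.
\end{proof}

Let $\mathscr P$ be a set of primes up to $R$, none of which divides $k^\dagger$ or an element of $\mathscr Y$. Let $\mathscr U(U)$ be the set of squarefree numbers in $(U/2,U]$ with all prime factors in $\mathscr P$. Recalling \eqref{4.4}, put $g^\sharp(\alpha)=|g(\alpha)|$ for $\alpha\in\mathscr E$, and $g^\sharp(\alpha)=0$ otherwise. Then define
\[
F_U(\alpha)=\sum_{u\in\mathscr U(U)}g^\sharp(\alpha u^k).
\]

\begin{theorem}\label{thm5.2}
Let $s\ge8$ and $\Delta\ge\max\{(\kappa+4\xi)k,\,k-s/2\}$. Then, uniformly in $\mathscr Y$, $\mathscr P$ and $U\le Y^\xi$, one has
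\[
\int_0^1F_U(\alpha)^s\dd\alpha\ll Y^CU^{s-k+\Delta}\int_0^1|g(\alpha)|^s\dd\alpha .
\]
\end{theorem}

\begin{proof}
Write $I(U)$ for the left hand side, and put
\[
\lambda=s-k+\Delta\ge s/2,\qquad A=(2M^C)^k\int_0^1|g(\alpha)|^s\dd\alpha .
\]
Since $M^k\le Y$, it suffices to prove that $I(U)\le AU^\lambda$. For $U<1$ the sum $F_U$ is empty. For $1\le U\le2M^C$ the claim follows from the bound $I(U)\le U^s\int_0^1|g|^s\dd\alpha$. Suppose then that $2M^C<U\le Y^\xi$, and that the claim holds for all arguments up to $U/2$.

When $F_U(\alpha)>0$, define a probability measure on $\mathscr U(U)$ by $\omega(u)=g^\sharp(\alpha u^k)/F_U(\alpha)$. For every $d$ one has
\begin{equation}\label{5.1}
\omega[d]F_U(\alpha)\le F_{U/d}(\alpha d^k).
\end{equation}
By \eqref{5.1}, those $\alpha$ for which $\omega[d]>d^{-1/4}$ for some $d\ge M$ contribute to $I(U)$ at most
\[
\sum_{d\ge M}d^{s/4}I(U/d)\le AU^\lambda\sum_{d\ge M}d^{-2}\le\tfrac12AU^\lambda .
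\]

For every other $\alpha$ with $F_U(\alpha)>0$, Lemma \ref{lem5.1} and \eqref{5.1} supply standard moduli $m_1,\ldots,m_r\in(M^{1-\xi},M]$, composed of primes in $\mathscr P$, such that
\[
\alpha\in\mathscr B(\mathbf m)\qquad\text{and}\qquad F_U(\alpha)\le m(\log M)^2F_{U/m}(\alpha m^k).
\]
Here $Q^r\le m^{k/(1-\xi)}$. Also $(\kappa+2\xi)/(1-\xi)\le\kappa+3\xi$, because $\kappa+3\xi\le1$. We average over the translates $\alpha+w/m^k$ and apply Lemma \ref{lem4.3}, obtaining
\[
\int_{\mathscr B(\mathbf m)\cap[0,1]}F_{U/m}(\alpha m^k)^s\dd\alpha\le m^{(\kappa+3\xi)k-k}I(U/m)\le AU^\lambda m^{-s-\xi k}.
\]
Since $\xi k\ge2$, the remaining $\alpha$ contribute to $I(U)$ at most
\[
AU^\lambda(\log M)^{2s}\Bigl(\sum_{m_1>M^{1-\xi}}m_1^{-2}\Bigr)^r\le\tfrac12AU^\lambda .
\]
This completes the induction.
\end{proof}

\section{Admissible exponents}
The factor $Y^C$ in Theorem \ref{thm5.2} is harmless when $k$ is large, because $C$ is independent of $k$. We exploit this to pass from one moment to a higher one.

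\begin{lemma}\label{lem6.1}
Let $0<\kappa\le\frac23$ and $0<\xi\le\frac19$, and let $k$ be sufficiently large in terms of $\kappa$ and $\xi$. Let $s$ and $t$ be even integers with $s\ge8$ and $0\le t<s$, and suppose that $\Delta_t$ is admissible for $t$. Then every $\Delta\le k$ with
\begin{equation}\label{6.1}
\Delta\ge\xi k+\max\bigl\{(\kappa+4\xi)k,\ k-s/2,\ \Delta_t-(s-t)(\sigma(\kappa)-2\xi)\bigr\}
\end{equation}
is admissible for $s$.
\end{lemma}

\begin{proof}
We show that if $\Delta'\ge\Delta$ is admissible for $s$, then so is $\Delta''=(\Delta'+\xi\Delta)/(1+\xi)$. Starting from $\Delta'=k$, this produces admissible exponents converging to $\Delta$, which suffices. Put $\lambda=s-k+\Delta''$, and note that $\lambda\ge s/2$. Since $s$ is even, the $s$-th moment of a sum of terms $e(\alpha x^k)$ counts solutions of an equation, and does not decrease when terms are added.

Let $V(X)$ be the $s$-th moment of the sum over the squarefree $z\in\mathscr A(X,R)$ coprime to $k^\dagger$. Write each $x\in\mathscr A(P,R)$ as $vz$, where $z$ is the product of the primes $p\nmid k^\dagger$ that divide $x$ exactly once. Then $v$ is the product of a squarefull number and a divisor of $k^\dagger$, and the sum of $v^{-1/2}$ over such $v\le P$ is $O(\log P)$. By Minkowski's inequality,
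\[
U_s(P,R)^{1/s}\le\sum_vV(P/v)^{1/s}.
\]
It is therefore enough to prove that $V(X)\ll P^\eps X^\lambda$ for $1\le X\le P$. This is trivial for $X\le P^{\eps/s}$. For larger $X$, by choosing $\eta$ small we may suppose that $R$ is at most an arbitrarily small fixed power of $X$. We may also suppose that $R\ge2$.

Define $Y$ by $Y^{1+\xi}=XR$. Given $z$, multiply its prime factors in increasing order for as long as the product $y$ does not exceed $Y$, and write $z=uy$. Either $u=1$ or $y>Y/R$, and so $u\le Y^\xi$. We sort the numbers $z$ by the largest prime factor $\pi$ of $y$, with $\pi=1$ if $y=1$, and by the dyadic range of $u$. It follows that
\[
V(X)\ll(R\log X)^s\max_{\pi\le R}\ \max_{1\le U\le Y^\xi}\int_0^1\Bigl|\sum_{u\in\mathscr U(U)}g(\alpha u^k)\Bigr|^s\dd\alpha ,
\]
where $\mathscr Y=\mathscr A(Y,\pi)$, and $\mathscr P$ consists of the primes in $(\pi,R]$ not dividing $k^\dagger$.

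Write $|g|=g^\sharp+g^\flat$. We apply Theorem \ref{thm5.2} with $\Delta-\xi k$ in place of $\Delta$, as \eqref{6.1} permits. Since we may suppose that $C\le\xi^2k$, this gives
\[
\int_0^1F_U(\alpha)^s\dd\alpha\ll Y^{\xi(s-k+\Delta)}Y^{s-k+\Delta'+\eps}=Y^{(1+\xi)\lambda+\eps}.
\]
Next, we have $g^\flat\le\min\{|g|,Y^{1-\sigma+2\xi}\}$. Hence, by Minkowski's inequality and \eqref{6.1},
\[
\int_0^1\Bigl(\sum_{u\in\mathscr U(U)}g^\flat(\alpha u^k)\Bigr)^s\dd\alpha\ll Y^{\xi s}Y^{(s-t)(1-\sigma+2\xi)}Y^{t-k+\Delta_t+\eps}\le Y^{(1+\xi)(s-k)+\Delta+\eps},
\]
and this too is $O(Y^{(1+\xi)\lambda+\eps})$. Since $Y^{1+\xi}=XR$, the required bound for $V(X)$ follows.
\end{proof}

\begin{proof}[The proof of Theorem \ref{thm1.3}]
Let $J$ be a natural number, and put $h=(1-\delta)/J$ and $\delta_j=1-jh$. The function $\sigma$ is continuous and positive on $(0,1]$. We may therefore choose first $J$ large, with $h<\delta$, and then $\xi\le\min\{\frac19,\frac h5\}$ small, so that the denominators below are positive and
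\begin{equation}\label{6.2}
\sum_{j=1}^J\frac{h+\xi}{\sigma(\delta_{j+1})-2\xi}<\Theta'.
\end{equation}
Put $t_0=0$, and let $t_j-t_{j-1}$ be the least even integer not smaller than $k$ times the $j$-th summand in \eqref{6.2}.

We claim that when $k$ is large, $\delta_jk$ is admissible for $t_j$ $(0\le j\le J)$. This is trivial for $j=0$. For the inductive step, apply Lemma \ref{lem6.1} with
\[
s=t_j,\qquad t=t_{j-1},\qquad\Delta=\delta_jk,\qquad\kappa=\min\{\tfrac23,\delta_{j+1}\},
\]
noting that $\sigma(\kappa)=\sigma(\delta_{j+1})$. The first condition in \eqref{6.1} holds because $5\xi\le h$. The second holds because $\sigma\le\frac12$, whence $t_j\ge2j(h+\xi)k$. The third holds by the choice of $t_j$. This proves the claim.

By \eqref{6.2} we have $t_J\le\Theta'k$ for large $k$. The trivial bound $|f(\alpha;P,R)|\le P$ now shows that $\delta k$ is admissible for every $s\ge\Theta'k$.
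\end{proof}

\section{The circle method: final steps}
The passage from admissible exponents to representations is carried out in \cite{BW}. We quote it in the following form.

\begin{lemma}\label{lem7.1}
Let $k\ge10$, and let $s\ge\frac32k$ be an integer. Either let $\mathscr X=\mathbb N$ and $\phi=\frac12$, or let $\mathscr X$ be the set of primes and $\phi=\frac18$. Suppose that there are admissible exponents satisfying one of the following conditions.

{\rm (a)} One has $2\Delta_s<\phi k$.

{\rm (b)} For some $l\in\mathbb N$ and some real $t\ge0$, one has $2l<s$, $2\Delta_{2l}\le k$ and
\[
2\Delta_{s+t}<\Bigl(1-\frac t{s-2l}\Bigr)\phi k .
\]
Then, for large $n$, the equation \eqref{1.2} has $\gg Nn^{s/k-1}$ solutions in natural numbers with $x\in\mathscr X$, where $N=|\mathscr X\cap[1,\sqrt n]|$.
\end{lemma}

\begin{proof}
In the language of \cite[Sections 2 and 6]{BW}, the squares of the elements of $\mathscr X$ form a regular $\phi$-set satisfying Hypothesis H. Moreover $s>k+4$. When $k$ is not a power of $2$, the assertion is therefore \cite[Theorem 4.3]{BW} in case (a), and \cite[Theorem 6.3]{BW} in case (b).

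When $k$ is a power of $2$, these theorems give the lower bound with $N'-o(N)$ in place of $N$. Here $N'$ counts the $x\in\mathscr X$ with $x^2\le n/2$ and $n-x^2\equiv j\mmod{4k}$ for some $j$ with $1\le j\le s$. As in \cite[Section 4]{BW}, choose $j$ with $1\le j\le8$ and $n-j\equiv1\mmod8$. Then $n-j$ is the square of an odd class modulo $4k$, and hence $N'\gg N$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{thm1.1}]
Since $\Theta$ is continuous and $\Theta(\frac14)=c$, there is a number $\delta<\frac14$ with $\Theta(\delta)<c'$. By Theorem \ref{thm1.3}, the exponent $\delta k$ is admissible for $s\ge c'k$ once $k$ is large. As $c'>\frac32$, Lemma \ref{lem7.1}(a) applies with $\mathscr X=\mathbb N$. The final assertion follows on taking $c<c'<1.745$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{thm1.2}]
From \eqref{1.5} one finds that $\Theta(\frac12)=1.0287\ldots$ and $\Theta(\frac1{40})=3.4897\ldots$. Let $k$ be large and $s\ge2.57k$. Choose $l\in\mathbb N$ with $1.029k\le2l\le1.03k$, and put $t=0.92k$. By Theorem \ref{thm1.3}, the exponents $\Delta_{2l}=k/2$ and $\Delta_{s+t}=k/40$ are admissible. Since
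\[
\frac t{s-2l}\le\frac{0.92}{1.54}<\frac35 ,
\]
Lemma \ref{lem7.1}(b) applies with $\phi=\frac18$, and the theorem follows.
\end{proof}

\section{Outlook}
The natural goal for this line of argument is the bound $s_0(k)\le(\frac32+o(1))k$. Since $\Delta_s\ge k-s/2$, the condition $\Delta_s<k/4$ cannot be met with fewer variables. Theorem \ref{thm1.1} covers about three fifths of the distance from $c_0$ to $\frac32$, and we have not been able to cover the rest.

What is missing is easily stated. The proof of Theorem \ref{thm1.3} uses the particular value of $\rho$ only through Lemma \ref{lem3.3}. If that lemma held with $\rho=1$ for every $\kappa>0$, then we would have $\Theta(\delta)=2(1-\delta)$, and the coefficient $\frac32$ would follow. We have proved it with $\rho=1$ only for $\kappa=\frac23$. The obstacle is the first condition in \eqref{3.4}, which arises because each dual sum is bounded by the sum of the absolute values of its terms.

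Finally, our results concern large $k$ only. The threshold is effective, but the constant $C$ of Lemma \ref{lem5.1} makes it very large, and we claim no improvement on \cite{BW} for small exponents.

\begin{thebibliography}{99}

\bibitem{ALWZ}
R. Alweiss, S. Lovett, K. Wu and J. Zhang, \emph{Improved bounds for the sunflower lemma}, Ann. of Math. (2) \textbf{194} (2021), 795--815.

\bibitem{WP}
J. Br\"udern and T. D. Wooley, \emph{On Waring's problem for larger powers}, J. reine angew. Math. \textbf{805} (2023), 115--142.

\bibitem{BW}
J. Br\"udern and T. D. Wooley, \emph{Partitio Numerorum: sums of squares and higher powers}, arXiv:2402.09537.

\bibitem{BWmaj}
J. Br\"udern and T. D. Wooley, \emph{Estimates for smooth Weyl sums on major arcs}, arXiv:2405.18608.

\bibitem{CD}
S. Chow and R. Dietmann, \emph{A linear bound in Waring's problem}, arXiv:2611.29821.

\bibitem{Dav}
M. Davidson, \emph{Linear bounds and restricted moments in Waring's problem}, arXiv:2611.38306.

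\bibitem{DW}
M. Davidson and T. D. Wooley, \emph{Efficient differencing and linear bounds in the Waring--Siegel problem}, arXiv:2611.38310 (an earlier version is by Davidson alone).

\bibitem{HB}
D. R. Heath-Brown, \emph{A large values estimate for Dirichlet polynomials}, J. London Math. Soc. (2) \textbf{20} (1979), 8--18.

\bibitem{Mil}
D. Mili\'cevi\'c, \emph{Sub-Weyl subconvexity for Dirichlet $L$-functions to prime power moduli}, Compos. Math. \textbf{152} (2016), 825--875.

\bibitem{RT}
P. Raghavendra and N. Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proc. 23rd ACM-SIAM Symposium on Discrete Algorithms, 2012, pp. 373--387.

\bibitem{Stan}
G. K. Stanley, \emph{The representation of a number as the sum of one square and a number of $k$-th powers}, Proc. London Math. Soc. (2) \textbf{31} (1930), 512--553.

\bibitem{V86}
R. C. Vaughan, \emph{On Waring's problem: one square and five cubes}, Quart. J. Math. Oxford (2) \textbf{37} (1986), 117--127.

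\bibitem{V89}
R. C. Vaughan, \emph{A new iterative method in Waring's problem}, Acta Math. \textbf{162} (1989), 1--71.

\bibitem{W92}
T. D. Wooley, \emph{Large improvements in Waring's problem}, Ann. of Math. (2) \textbf{135} (1992), 131--164.

\bibitem{W93}
T. D. Wooley, \emph{The application of a new mean value theorem to the fractional parts of polynomials}, Acta Arith. \textbf{65} (1993), 163--179.

\bibitem{W26}
T. D. Wooley, \emph{Explicit linear bounds in Waring's problem}, preprint, 2026, Hexagon 2611.01301.

\end{thebibliography}

\end{document}
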